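\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\bu}{\mathbf u}
\newcommand{\bV}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\newcommand{\inn}{^{\mathrm i}}

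\begin{document}

\title[Chemotaxis--fluid systems with critical mass]{Global Existence and the Exact Aggregation Rate for Chemotaxis--fluid Systems with Critical Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kong, Lai and Wei proved that the Keller--Segel system, coupled by friction to the Navier--Stokes equations in a bounded planar domain, has global solutions when the mass is subcritical. They conjectured that the velocity is then uniformly bounded, and that solutions with critical mass are also global.

We prove both conjectures and determine the growth of solutions with the critical mass $4\pi$. Suppose that the boundary curvature does not vanish at the critical points of the Robin function. Then every unbounded solution concentrates at critical points of positive curvature, and its maximal density grows exponentially. The exponent is twice the principal eigenvalue of an explicit singular Schr\"odinger operator. It depends neither on the strength of the fluid coupling nor on the relaxation time of the signal. No symmetry or smallness is assumed, and unbounded solutions exist in every uniformly convex domain.

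The main new tool is an almost Lipschitz estimate in time for the free energy. It shows that the fluid and the delayed signal cannot deform a boundary spot quickly.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Om\subset\mathbb R^2$ be a smooth bounded domain, and let $\iota\ge0$, $\e_0>0$. We study the chemotaxis--fluid model
\begin{equation}\label{sys}
\begin{cases}
n_t+\bu\cdot\nb n=\Delta n-\nb\cdot(n\nb c),&x\in\Om,\ t>0,\\
\iota c_t=\Delta c-c+n,&x\in\Om,\ t>0,\\
\bu_t+\bu\cdot\nb\bu+\nb P=\Delta\bu+\e_0n\nb c,\quad\nb\cdot\bu=0,&x\in\Om,\ t>0,\\
\pd_\nu n=\pd_\nu c=0,\quad\bu\cdot\nu=0,\quad(\mathbb S\bu\,\nu)_\tau=0,&x\in\pd\Om,\ t>0.
\end{cases}
\end{equation}
Here $n$ is the cell density, $c$ the signal, $\bu$ the velocity, and $\mathbb S\bu$ the symmetric part of $\nb\bu$. The data $n_0\in C(\overline\Om)$ and, if $\iota>0$, $c_0\in W^{1,\infty}$ are nonnegative and nonzero. The field $\bu_0\in H^2$ is solenoidal and satisfies the boundary conditions. The mass $M=\int n$ is conserved. Its critical value is $M_0=8\pi$ for rotationally symmetric data in a disc, and $M_0=4\pi$ otherwise.

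Without the fluid, solutions with $M<M_0$ are bounded \cite{NSY}. Global existence for $M=4\pi$ is due to Ohtsuka, Senba and Suzuki \cite{OSS} when $\iota=0$, and to Horstmann \cite{Ho1} when $\iota>0$. The paper \cite{OSS} also relates the motion of a concentration point to the Robin function. Choi and Seo \cite{CS} showed that infinite-time blow-up at mass $4\pi$ is generic for the J\"ager--Luckhaus model in a disc. Horstmann \cite{Ho2} found such solutions in a disc with a parabolic signal and small degradation. Exact rates at critical mass are known for the radial Dirichlet problem \cite{KS} and in the plane \cite{BC}. In both cases the signal is elliptic, there is no fluid, and the growth is subexponential.

The friction coupling was introduced by Gong and He \cite{GH}; see \cite{LWZ,WWZ} for the critical mass in the plane. Kong, Lai and Wei \cite{KLW} posed the problem \eqref{sys} and proved global existence for $M<M_0$. Following \cite{dPW}, they also constructed stationary boundary spots when $\e_0$ is small. They conjectured global existence for $M=M_0$ and a uniform velocity bound for $M<M_0$.

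Our aims are to prove these conjectures and to find the optimal growth bound at mass $4\pi$. Let $G$ be the Neumann Green function of $1-\Delta$, and put
\[
v=\int G(\cdot,x)n(x)\,dx,\qquad g=c-v,\qquad j=\nb n-n\nb c,\qquad\cF(n)=\int n\log n-\frac12\int nv.
\]
We use the free energy of \cite{GH,KLW} in the following form.

\begin{lemma}
The functional $\cJ=\cF(n)+\frac12\|g\|_{H^1}^2+\frac1{2\e_0}\|\bu\|_2^2$ satisfies
\[
-\frac{d\cJ}{dt}=\cD:=\int\frac{|j|^2}n+\iota\|c_t\|_2^2+\frac2{\e_0}\|\mathbb S\bu\|_2^2.
\]
\end{lemma}

\begin{proof}
The first two terms of $\cJ$ add up to $\int n(\log n-c)+\frac12\|c\|_{H^1}^2$. Their derivative is $-\int|j|^2/n-\iota\|c_t\|_2^2+\int\bu\cdot j$. Since $n\nb c=\nb n-j$, the derivative of the third term is $-\frac2{\e_0}\|\mathbb S\bu\|_2^2-\int\bu\cdot j$.
\end{proof}

\begin{theorem}\label{T1}
If $M\le M_0$, then \eqref{sys} has a global classical solution, and $\int_0^t\|n\|_2^2\le Ce^{Ct}$. If $M<M_0$, then
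\[
\sup_{t>0}\big(\|n\|_\infty+\|c\|_{W^{1,\infty}}+\|\bu\|_\infty\big)<\infty.
\]
\end{theorem}

For $\xi\in\pd\Om$, let $\kappa(\xi)$ be the curvature, which is positive for a disc. Write $G_\xi=G(\cdot,\xi)$. The Robin function and the eigenvalue that governs the growth are
\begin{align*}
H(\xi)&=\lim_{x\to\xi}\Big(G_\xi(x)+\frac1\pi\log|x-\xi|\Big),\\
\mu(\xi)&=\inf_{\|\varphi\|_2=1}\int_\Om|\nb\varphi|^2+\big(4\pi^2|\nb G_\xi|^2+2\pi G_\xi\big)\varphi^2>0.
\end{align*}

\begin{theorem}\label{T2}
Let $M=4\pi$, and let $\iota\ge0$ and $\e_0>0$ be arbitrary.

\textup{(a)} Assume that $\kappa\neq0$ at every critical point of $H$ on $\pd\Om$. Suppose that $\|n(t)\|_\infty$ is unbounded. Then there are a connected set $\Sigma$ of critical points of $H$, on which $\kappa>0$, and a curve $\xi(t)\in\pd\Om$ with $\operatorname{dist}(\xi(t),\Sigma)\to0$, such that
\begin{align}
\log\|n(t)\|_\infty&=2\int_0^t\mu(\xi(s))\,ds+o(t),\label{rate1}\\
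\log\int_\Om|x-\xi(t)|\,n(x,t)\,dx&=-\int_0^t\mu(\xi(s))\,ds+o(t)\label{rate2}
\end{align}
as $t\to\infty$. In particular, if $H$ is constant on no arc, or if $\Om$ is a disc, then
\[
\lim_{t\to\infty}\frac1t\log\|n(t)\|_\infty=2\mu(\xi_*),\qquad\xi_*\in\Sigma.
\]

\textup{(b)} Unbounded solutions exist if $\kappa>0$ on all of $\pd\Om$, and also if $H$ has a strict local maximum at a point where $\kappa>0$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item Both parts apply to every uniformly convex domain. Hence the uniform bound of Theorem \ref{T1} fails at mass $4\pi$, and its exponential bound cannot be replaced by a subexponential one (use $\|n\|_2\gtrsim1/\int n|x-\xi|$).
\item According to \cite[\S1.2]{Ho1}, global existence and boundedness at critical mass have been stated for a fully parabolic system with the same force. We have not seen that work. For \eqref{sys}, boundedness is false by part (b).
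\item The fluid can prevent $\xi(t)$ from converging. In a disc with $\iota=0$, superposing a rigid rotation maps solutions to solutions, because the Coriolis force is a gradient.
\item We do not determine the rate at a critical point with $\kappa=0$, or the size of the terms $o(t)$.
\end{itemize}
\end{remark}

The heuristic picture is simple. The mass outside the spot is absorbed at the rate $\mu$, and the curvature keeps the width of the spot proportional to that mass. The difficulty is that the drift $\bu+\nb g$ is controlled only in scaling-critical norms, and is not exponentially small. A priori it could destroy the spot in a short burst. Three ingredients exclude this.
\begin{itemize}
\item The dissipation controls the $L^1$ distance from $n$ to a Liouville bubble, with an almost linear rate.
\item The spot acts on $(\bu,g)$ as a point source, and points have zero capacity. From this we deduce that $\cJ$ is almost Lipschitz, down to time intervals as short as the width of the spot.
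\item In a virial identity with a backward Gaussian weight, the fluid term vanishes on a bubble and the term containing $c_t$ is a time derivative.
\end{itemize}

Section \ref{S2} proves Theorem \ref{T1}. Sections \ref{S3}, \ref{S4} and \ref{S5} develop the three ingredients. Section \ref{S6} treats the outer region, and Section \ref{S7} proves Theorem \ref{T2}. We write $a\ls b$ for $a\le Cb$, and $a\asymp b$ for $a\ls b\ls a$. Constants may depend on $\Om,\iota,\e_0$, on fixed exponents, and on an upper bound for $\cJ(0)$. In the proof of Theorem \ref{T1} they may also depend on the data.

\section{Global Existence: Subcritical and Critical Mass}\label{S2}

By \cite[\S3.2 and Appendix A]{KLW}, there is a unique maximal classical solution. It continues as long as $\|n\|_\infty+\|c\|_{W^{1,\infty}}+\|\bu\|_{W^{1,q}}$ stays bounded, where $q>2$. For $t>0$ it is smooth and $n>0$ on $\overline\Om$.

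\subsection{Preliminaries}
The inequality of Chang and Yang \cite{CY} states that
\begin{equation}\label{MT}
\log\int e^f\le\frac1{8\pi}\|\nb f\|_2^2+\frac1{|\Om|}\int f+C,\qquad f\in H^1(\Om).
\end{equation}
By Jensen's inequality, $\cF(n)\ge\frac12\|\nb v\|_2^2-M\log\int e^v+M\log M$. Hence $\cF\ge-C$ if $M\le4\pi$. In the radial case $v$ is a bounded constant on $\pd\Om$. Moser's inequality in $H_0^1$ \cite{Mo}, which has the constant $1/16\pi$, then gives the same bound for $M\le8\pi$.

Set $D=1+\cD$. Since $(1-\Delta)g=-\iota c_t$, the energy identity and Korn's inequality give, for $M\le M_0$ and $p<\infty$,
\begin{equation}\label{basic}
\begin{gathered}
\|g\|_{H^1}+\|\bu\|_2+\|v\|_p+\|c\|_p+\int_0^t\cD\ls1,\\
\|g\|_{H^2}^2\ls\cD,\qquad\|\bu\|_{H^1}^2+\|\Delta c+n\|_2^2\ls D.
\end{gathered}
\end{equation}
We shall also use that, for $f\ge0$ and $N\ge2$,
\begin{equation}\label{dual}
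\int f|b|\ls\|b\|_{H^1}\big(\sqrt{\log N}\,\|f\|_1+N^{-1}\|f\|_2\big).
\end{equation}
This follows from H\"older's inequality and $\|b\|_p\le C\sqrt p\,\|b\|_{H^1}$ with $p=2+\log N$. Finally, put
\[
Q=\log\Big(e+\int n^{-1}\Big),\qquad\cP=\log(e+\|n\|_2).
\]

\begin{lemma}\label{Lode}
We have $Q'\ls D$ and $\frac d{dt}\|n\|_2^2\ls(\|n\|_2^2+D)\|n\|_2^2$.
\end{lemma}

\begin{proof}
The transport term drops out of both computations. With $f=n^{-1/2}$,
\[
\frac d{dt}\|f\|_2^2=-8\|\nb f\|_2^2+2\int f^2\Delta c,\qquad
\frac d{dt}\|n\|_2^2=-2\|\nb n\|_2^2-\int n^2\Delta c.
\]
In the first identity use $\Delta c\le\Delta c+n$. Then apply \eqref{basic} and $\|h\|_4^2\ls\|h\|_2\|h\|_{H^1}$ to both.
\end{proof}

\begin{lemma}\label{Lreg}
There is $\eta>0$ with the following properties. If $\int(n-s)_+\le\eta$, then $\|n\|_2^2\ls s+D$. If every ball of radius $\rho$ carries mass at most $\eta$, then $\|n\|_2^2\ls\rho^{-2}+D$.
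\end{lemma}

\begin{proof}
Expanding $|j|^2/n$ gives $\int|\nb n|^2/n\le\cD-2\int n\Delta c\ls\|n\|_2^2+D$. In the first case $\int_{n>2s}n\le2\eta$. The embedding $W^{1,1}\subset L^2$ therefore yields
\[
\|(n-2s)_+\|_2^2\ls\eta\int|\nb n|^2/n+1.
\]
In the second case, apply the embedding to $\chi_in$, where $\sum\chi_i^2=1$ is a partition at scale $\rho$. This gives $\|n\|_2^2\ls\eta\int|\nb n|^2/n+\rho^{-2}+1$. In both cases the first term is absorbed for small $\eta$.
\end{proof}

The next proof is a quantitative version of Ding's level-set argument; see \cite{CL}.

\begin{lemma}\label{Lstat}
Let $m=M_0-M+\int\min(n,1)$. There is $p<\infty$ such that $\|n\|_2^2\ls m^{-p}D$. In particular, $\|n\|_2^2\le e^{CQ}D$.
\end{lemma}

\begin{proof}
For a regular value $s$ of $n$ and of $n|_{\pd\Om}$, with $s<\max n$, define
\[
A=|\{n>s\}|,\quad k=\int_{n>s}n,\quad y=\int(n-s)_+,\quad a=\frac1s\int_{n=s}|\nb n|,\quad d=\int_{n=s}\frac{|j|^2}{n|\nb n|}.
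\]
Let $l$ be the length of $\{n=s\}$. We claim that
\[
l^2\ge\tfrac12M_0A(1-C\sqrt A).
\]
We may assume that $l$ and $A$ are small. A component of the level curve, of length $l_i$, cuts off a piece of diameter $O(l_i)$. Flattening the boundary and using the isoperimetric inequality in a half-plane bounds its area by $l_i^2(1+Cl_i)/2\pi$. These pieces cover $\{n>s\}$, which proves the claim for $M_0=4\pi$. In the radial case the components are circles, and $l^2\ge4\pi A$.

Integrating $\Delta c$ over $\{n>s\}$ gives $a\le k+C\sqrt{AD}+\sqrt{ad}$. As $A\le k/s$, it follows that $\sqrt a\le\sqrt k+C\sqrt{D/s}+\sqrt d$. The coarea formula and the Cauchy--Schwarz inequality give $-k'\ge l^2/a$. Consequently
\[
-kk'\ge\tfrac12M_0A-C\sqrt D\,s^{-3/2}-C\sqrt d\,s^{-1}.
\]
Since $\int_s^\infty A=y$ and $\int_0^\infty d\le\cD$, integration yields $k^2\ge M_0y-C\sqrt{D/s}$.

For $s\ge1$ we have $M_0-y\ge m$. Hence, if $s\ge s_0:=CD/m^2$ with $C$ large and $y\ge\eta$, then $k^2-y^2\ge\frac\eta2(M_0-y)$. This gives
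\[
s(M_0-y)'=k-y\ge\frac{\eta}{4M_0}(M_0-y).
\]
Thus $y\le\eta$ at a level $s\ls s_0m^{-4M_0/\eta}$, and Lemma \ref{Lreg} applies. The last assertion follows from $\int\min(n,1)\ge|\Om|^2/\int(1+n^{-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
As in \cite{OSS,LWZ,Ho1}, the point is that some mass remains unconcentrated. By Lemma \ref{Lode}, $Q\ls1+t$ away from $t=0$. Lemma \ref{Lstat} gives $\int_0^t\|n\|_2^2\le Ce^{Ct}$, and Lemma \ref{Lode} then bounds $\|n\|_2$ on bounded time intervals. If $M<M_0$, or if $Q$ stays bounded, then $\int_t^{t+1}\|n\|_2^2\ls1$. The uniform Gronwall lemma then gives $\sup_t\|n\|_2<\infty$.

Let $N_p=\sup_{[0,t]}\|n\|_p$ and $B=1+\sup_{[0,t]}\|\nb c\|_\infty$. Testing with $n^{2p-1}$ and using Nash's inequality gives
\[
N_{2p}^{2p}\le\max\big(\|n_0\|_{2p}^{2p},\,Cp^2B^2N_p^{2p}\big).
\]
Iterating over $p=1,2,4,\dots$ yields $N_\infty\ls B^2$. Elliptic or heat semigroup estimates give $B\ls1+N_p\le1+N_2^{2/p}N_\infty^{1-2/p}$ for every $p>2$. Taking $p$ close to $2$, we obtain
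\begin{equation}\label{Linf}
\|n(t)\|_\infty\le C_\si\sup_{s\le t}\big(1+\|n(s)\|_2\big)^{2+\si}\qquad\text{for all }\si>0.
\end{equation}
In particular $\|c\|_{W^{1,\infty}}$ and the force $n\nb c$ are bounded.

Let $A_S$ be the Stokes operator plus the identity. Its domain lies in $H^2$ \cite[Theorem 1.2]{KLW}. Testing with $A_S\bu$ gives $\frac d{dt}\|A_S^{1/2}\bu\|_2^2\ls1+\|A_S^{1/2}\bu\|_2^4$. By \eqref{basic} and the uniform Gronwall lemma, $\|\bu\|_{H^1}$ is bounded. For $\frac12<\beta<1$ we then have $\|\bu\cdot\nb\bu\|_2\ls\|\bu\|_\infty\ls\|A_S^\beta\bu\|_2^{1/2}$. Duhamel's formula bounds $\|A_S^\beta\bu\|_2$, and hence $\|\bu\|_{W^{1,q}}$. So the solution is global. All these bounds are uniform in time when $\|n\|_2$ is. \qed

\section{Approximation by Spots and Error Estimates}\label{S3}

From now on $M=4\pi$.

\subsection{Conformal coordinates}
Fix a component $\Gamma$ of $\pd\Om$. Let $z$ map the component of $\widehat{\mathbb C}\setminus\Gamma$ containing $\Om$ conformally onto the unit disc. It is smooth on $\overline\Om$, with $z'\ne0$. Put
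\[
\xi_\theta=z^{-1}(e^{i\theta}),\qquad w=w_\theta=i\,\frac{e^{i\theta}-z}{e^{i\theta}+z},\qquad\alpha=\Big|\frac{dw}{dx}\Big|^2=\frac14|w+i|^4|z'|^2.
\]
Then $w$ maps $\Om$ into the upper half-plane, $\Gamma$ onto the extended real line, and $\xi_\theta$ to $0$. We have $\pd_\theta w=-\frac12(1+w^2)$. The conformal formula for the curvature reads $\pd_2\alpha=2\kappa\sqrt\alpha$ on $\Gamma$, where $\pd_2=\pd/\pd(\operatorname{Im}w)$.

Define $K$ by
\begin{align*}
G(x_1,x_2)-K(x_1,x_2)&=-\frac1{2\pi}\log|(z_1-z_2)(1-z_1\bar z_2)|\\
&=G_0(w_1,w_2)+\frac1\pi\log\frac{|w_1+i||w_2+i|}2,
\end{align*}
where $G_0=-\frac1{2\pi}\log|(w_1-w_2)(w_1-\bar w_2)|$. In each variable, $\Delta K=G$ and $\pd_\nu K=|z'|/2\pi$ on $\Gamma$. By elliptic regularity, $K$ is $C^1$ as long as one variable lies in a closed collar $\Om_1$ of $\Gamma$. On $\Gamma$ we have $H(\xi)=K(\xi,\xi)-\frac1\pi\log|z'(\xi)|$. Let $T$ be a smooth field supported in $\Om_1$ which, near $\Gamma$, generates the rotations of the $z$-disc.

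We regard densities as measures. Thus $n\,dx=\tilde n\,dw$, with $\tilde n=0$ outside $w(\Om)$. Let $v_0=\int G_0(\cdot,w)\tilde n\,dw$. Fix $r_0>0$ such that the half-disc $\{|w|\le3r_0\}$ lies in $\Om_1$ for all $\theta$. There $|\nb(v-v_0)|\ls1$. For $\zeta=p+i\la$ with $\la>0$, the \emph{bubble} $U_\zeta$ is the measure on the half-plane with density
\[
\tilde U_\zeta=\frac{8\la^2}{(\la^2+|w-p|^2)^2},\qquad\int U_\zeta=4\pi,\qquad\int w\,U_\zeta=4\pi\zeta.
\]
Its $G_0$-potential is $\log\tilde U_\zeta$ plus a constant. The family of all bubbles does not depend on $\theta$.

For a field $X$ tangent to the boundary, let $k_X=X(x_1)\cdot\nb_1G+X(x_2)\cdot\nb_2G$. Then $\int nX\cdot\nb v=\frac12\iint k_X\,n\otimes n$. As observed by Senba and Suzuki \cite{SS}, the singularities cancel: $|k_X|\ls\|X\|_{C^1}$, where the norm may be taken on a ball of radius $C|x_1-x_2|$ about $x_1$. For $G_0$ in place of $G$, only $\sup|\nb X|$ is needed.

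\begin{lemma}\label{Lint}
Let $\xi\in\pd\Om$, $r=|x-\xi|$ and $a\ge1$. If $X$ is tangent to the boundary, $X(\xi)=0$ and $|\nb X|\le r^a$, then
\[
\Big|\int nX\cdot\nb(v-4\pi G_\xi)\Big|\ls\int nr\int nr^{a-1}.
\]
The same holds in the half-plane for $G_0$, with $\xi=0$ and $r=\min(|w|/R,1)$, uniformly in $R>0$.
\end{lemma}

\begin{proof}
The integral equals $\frac12\iint[k_X(x_1,x_2)-k_X(x_1,\xi)-k_X(\xi,x_2)]\,n\otimes n$. Let $d_i=|x_i-\xi|$ and assume $d_2\le d_1$. If $d_2\ge d_1/C$, each term is $O(r_1^a)$. Otherwise, the bounds $|\nb G|\ls|x_1-x_2|^{-1}$ and $|\nb_1\nb_2G|\ls|x_1-x_2|^{-2}$ show that the bracket is
\[
O\big(|X(x_1)|d_2/d_1^2+|X(x_2)|/d_2\big).
\]
In both cases it is $O(r_1^{a-1}r_2)$.
\end{proof}

\subsection{Stability of the bubble}
Put $\cI=1+\int n|\nb(\log n-v)|^2$. Estimating $\int n|\nb g|^2$ by H\"older's inequality as in \eqref{dual}, we find
\begin{equation}\label{ID}
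\cI-1\ls\cP\cD.
\end{equation}
Stability in terms of the energy deficit is proved in \cite{Ca}. We need an almost linear estimate in terms of the dissipation.

\begin{lemma}\label{Lbub}
Let $\si>0$. If $\delta_0:=\sqrt{\cI}/\|n\|_2$ is small enough, there are $\Gamma$, $\theta$ and $\la\asymp\|n\|_2^{-1}$ such that $\|n-U_{i\la}\|_1\le\delta_0^{1-\si}$. If moreover $\cI\le2$, then
\begin{equation}\label{tail}
\int_{|w|<R}n|w|^2\ls\la^2\log(1/\la)+R^4\qquad\text{for }R\le\la^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} Consider a sequence with $\delta_0\to0$, and rescale lengths by $\|n\|_2^{-1}$, preserving mass. Since $\int|\nb n|^2/n\le\cI+2\|n\|_2^2$, the rescaled $\sqrt n$ is bounded in $H^1$ and has $L^4$ norm one. After translation, a subsequence therefore has a nonzero weak limit on the plane or a half-plane. The rescaled $\nb v$ is bounded in $L^4$. The limit satisfies $\nb n=n\nb v$ and $-\Delta v=n$, with the Neumann condition, so $n=Ce^v$.

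By \cite{CL}, every finite-mass solution of Liouville's equation in the plane is a standard bubble of mass $8\pi$. The limit is thus a half-plane bubble, and it carries the whole mass. Hence $\|n-U\|_1=o(1)$ for a bubble $U$ of width $\la\asymp\|n\|_2^{-1}$.

\emph{Step 2: passage to the sphere.} The metric $\frac12\tilde U|dw|^2$ makes the half-plane a unit hemisphere. Extend $\varrho=2\tilde n/\tilde U$ evenly to $S^2$. Then $\eta:=\|\varrho-2\|_1=o(1)$. By Hersch's degree argument, a small change of $U$ makes $\varrho$ orthogonal to the first spherical harmonics. We choose $\theta$ so that $U=U_{i\la}$.

Let $-\Delta_{S^2}\Phi=\varrho-2$ with $\int\Phi=0$. Then $\|\Phi\|_4\ls\eta$. By Jensen's inequality, as in \cite{BM}, $e^{|\Phi|}$ is bounded in any fixed $L^p$ once $\eta$ is small.

Put $h=(\varrho e^{-\Phi})^{1/2}$. Up to a constant, $2\log h=\log\tilde n-v_0$. On $\{|w|<r_0\}$ this differs from $\log n-v$ by a function with bounded gradient. Let $d$ be the spherical distance to $w=\infty$. Since $\tilde U\asymp\la^{-2}d^4$, we obtain
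\begin{equation}\label{wH}
\int_{d>C\la}d^4e^\Phi|\nb h|^2\ls\delta_0^2.
\end{equation}

\emph{Step 3: away from the pole.} Let $h_0$ be the mean of $h$ over $\{d>1\}$. It is bounded, since $(\int h)^2\le\int\varrho\int e^{-\Phi}$. Consider the overlapping annuli $A_k=\{d\asymp2^{-k}\}$ with $2^{-k}\gtrsim\sqrt{\delta_0}$. By \eqref{wH}, $\|\nb h\|_{L^q(A_k)}\ls4^k\delta_0$ for $q<2$. Take $q$ close to $2$, apply the Sobolev--Poincar\'e inequality, and sum the differences of successive means. This gives
\[
\|h-h_0\|_{L^4(A_k)}\ls|A_k|^{1/4}\,2^{(2+\si)k}\delta_0.
\]
As $\|e^\Phi\|_{L^2(A_k)}\ls2^{-(1-\si)k}$, the function $f=\varrho-h_0^2e^\Phi$ satisfies $\int_{A_k}|f|\ls2^{3\si k}(\delta_0+4^k\delta_0^2)$. On the cap $\{d<\sqrt{\delta_0}\}$ we have $\int e^\Phi\ls\delta_0^{1-\si}$. Therefore
\begin{equation}\label{cap}
\big\|f-\varrho\mathbf 1_{\{d<\sqrt{\delta_0}\}}\big\|_1\ls\delta_0^{1-2\si}.
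\end{equation}

\emph{Step 4: linearization.} We have
\[
(-\Delta_{S^2}-2)\Phi=f+(h_0^2-2)e^\Phi+2(e^\Phi-1-\Phi),
\]
and the last term is $O(\eta^2)$ in $L^1$. Integration gives $|h_0^2-2|\ls\|f\|_1+\eta^2$. Now test with the first harmonic that equals $1$ at the pole. By \eqref{cap}, the mass of $\varrho$ in the cap is $O(\delta_0^{1-2\si}+\eta\|f\|_1+\eta^2)$. Hence $\|f\|_1\ls\delta_0^{1-2\si}+\eta^2$.

Since $\Phi$ is orthogonal to the kernel of $\Delta_{S^2}+2$, the same bound holds for $\|\Phi\|_1$, and then for $\eta=\|\Delta_{S^2}\Phi\|_1$. So $\eta\ls\delta_0^{1-2\si}$. This proves the first assertion, as $\si$ is arbitrary.

If $\cI\le2$, then $\eta\le\la^{1/2}$ and $\|\varrho\|_2\ls\la^{-2}$, so $\Phi$ is bounded. Hardy's inequality and \eqref{wH} give $\int_{d>C\la}d^2(h-h_0)^2\ls\la^2$. Now \eqref{tail} follows from $\varrho\ls1+(h-h_0)^2$ and $\la+|w|\asymp\la/d$.
\end{proof}

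\begin{lemma}\label{Len}
There is a constant $C_\Gamma$ such that $\cR=C_\Gamma-8\pi^2H$ has the following property. If $\xi\in\Gamma$ and $\ell=\int n|x-\xi|$ is small, then for every bubble $U$,
\[
-C\ell\log(1/\ell)\le\cF(n)-\cR(\xi)\le\int n\log(\tilde n/\tilde U)+C\ell\cP.
\]
\end{lemma}

\begin{proof}
The sharp logarithmic Hardy--Littlewood--Sobolev inequality \cite{Be,CLo}, applied to the even extension, says that the bubbles minimize $\int\tilde n\log\tilde n-\frac12\iint G_0\,\tilde n\otimes\tilde n$ at mass $4\pi$. Let $\cF_0\ge0$ be the excess over the minimum. Direct computation gives
\begin{align*}
\cF_0&=\int n\log\frac{\tilde n}{\tilde U}-\frac12\iint G_0\,(n-U)^{\otimes2}\le\int n\log\frac{\tilde n}{\tilde U},\\
\cF&=\cF_0+\int n\log|z'|^2-\frac12\iint K\,n\otimes n+C_\Gamma.
\end{align*}
Also $|K(x_1,x_2)-K(\xi,\xi)|\ls(|x_1-\xi|+|x_2-\xi|)(1+|\log|x_1-x_2||)$, and the logarithm is not needed in $\Om_1$. This proves the upper bound. It also gives $\cF\ge\cR(\xi)-C\ell$ for densities supported in $\Om_1$.

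In general, take smooth $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in $\Om_1$ and equals $1$ near $\Gamma$. Let $m_i=\frac1{4\pi}\int\chi_in$. Then $m_2+1-m_1\ls\ell$, and $\omega:=m_1\chi_1+m_2\chi_2\le1$. Moreover $\iint G\,n\otimes n\le\sum_i\iint G(\chi_in)^{\otimes2}+C\ell$. Hence
\[
\cF(n)\ge\int(1-\omega)n\log n+\sum_im_i^2\,\cF(\chi_in/m_i)-C\ell.
\]
Since $\int(1-\omega)n\ls\ell$, the first term is at least $-C\ell\log(1/\ell)$. Use the previous bound for $i=1$, and $\cF\ge-C$ for $i=2$.
\end{proof}

\subsection{The concentrated regime}
When $n$ is close to a Dirac mass on $\Gamma$, define
\[
\theta(t)=\arg\int nz,\qquad\xi(t)=\xi_{\theta(t)},\qquad r=|x-\xi(t)|,\qquad\ell(t)=\int nr.
\]
Then $\|n\|_2^{-1}\ls\ell\ls\int n|x-\xi'|$ for every $\xi'\in\Gamma$. Put $\cS=\int(|j|+n|\bu|)$. For a fixed Lipschitz function $f$ we have $|\frac d{dt}\int nf|\le\|\nb f\|_\infty\cS$. In particular $|\dot\theta|+|\dot\ell|\ls\cS$.

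From here to the end of Section \ref{S5}, we fix $A\ge1$ and write $L=\log(1/\e)$. We work on an interval $[t_0,t_1]$ of length at most $2$ on which
\begin{equation}\label{H}
\ell\le\e,\qquad Q\le AL,\qquad\cD(t_0)\le A,\qquad\int_{t_0}^{t_1}\cD\le\delta.\tag{H}
\end{equation}
Constants may depend on $A$, and $o(1)$ refers to $\e+\delta\to0$. We write $a\lx b$ if, for every $\si>0$, we have $a\le\e^{-\si}b$ once $\e+\delta$ is small.

Lemma \ref{Lstat} gives $\|n\|_2\le\e^{-C}\sqrt D$. By \eqref{dual}, if $f\ge0$ and $\|f\|_2\le\e^{-C}\sqrt D$, then
\begin{equation}\label{drift}
\int f(|\bu|+|\nb g|)\ls\sqrt{LD}\,\|f\|_1+\e^{10}D.\quad\text{In particular,}\quad\cS\ls\sqrt{LD}+\e^{10}D.
\end{equation}
Whenever $D\le1/\e$, Lemma \ref{Lbub} and \eqref{ID} provide a bubble $U_*$. Its parameter $\zeta_*=p_*+i\la_*$ in the chart $w_{\theta(t)}$ satisfies
\begin{equation}\label{Ustar}
|\zeta_*|\ls\ell,\qquad\la_*\asymp\|n\|_2^{-1},\qquad\|n-U_*\|_1\le(\ell\sqrt D)^{1-o(1)}.
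\end{equation}
The density of $U_*$ in $x$ is at least $\la_*^2/C$. Splitting at the level $n=\la_*^{-6}$, we get $\int n\log(\tilde n/\tilde U_*)\ls L\|n-U_*\|_1+\la_*$. Lemma \ref{Len} now yields
\begin{equation}\label{FR}
-C\e L\le\cF(n)-\cR(\xi)\lx\e D.
\end{equation}
This also holds when $D>1/\e$, because $\cF\le\cJ(0)$.

\section{Dissipation Estimate: Stokes and Signal Equations}\label{S4}

Let $\bV=(\bu,g)$. We view it in $L^2_\si\times H^1$, where $L^2_\si$ is the space of solenoidal tangent fields, with $\|\bV\|^2=\e_0^{-1}\|\bu\|_2^2+\|g\|_{H^1}^2$. If $\iota=0$, then $g=0$ and second components are omitted. Let $\cA\ge0$ be the direct sum of the Stokes operator and $\iota^{-1}(1-\Delta)$. Put $\|\phi\|_\cV=\|(1+\cA)^{1/2}\phi\|$, so that $\|\bV\|_\cV^2\ls D$. For $\phi=(\phi_1,\phi_2)$, the equations read
\begin{equation}\label{weak}
\langle\bV_t+\cA\bV,\phi\rangle=\mathcal N(\phi)-\int j\cdot\phi_1-\int(n\bu-j)\cdot\nb\phi_2.
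\end{equation}
Here $\mathcal N(\phi)=-\e_0^{-1}\int(\bu\cdot\nb\bu)\cdot\phi_1$. Ladyzhenskaya's inequality gives
\begin{equation}\label{NS}
|\mathcal N(\phi)|\ls\min\big(\sqrt D\,\|\phi\|_\cV,\ D^{3/4}\|\phi_1\|_4\big).
\end{equation}

Let $\mathbb P_N$ be the spectral projection onto $\{\cA\le N^2\}$, and let $|\phi|=\|\phi_1\|_\infty+\|\phi_2\|_{W^{1,\infty}}$. The domain of $\cA$ lies in $H^2\times H^3$. Interpolation and the Brezis--Gallouet inequality therefore give, for $\phi=\mathbb P_N\phi$ and $2\le N\le\e^{-1/2}$,
\begin{equation}\label{Bern}
\begin{gathered}
|\phi|\ls\min\big(N\|\phi\|,\sqrt L\,\|\phi\|_\cV\big),\qquad\|\phi_1\|_4\ls\sqrt N\|\phi\|,\\
\|\nb\phi_1\|_4+\|\nb^2\phi_2\|_4\ls\sqrt N\|\phi\|_\cV.
\end{gathered}
\end{equation}
The next lemma removes the source terms from \eqref{weak}.

\begin{lemma}\label{Ltest}
Let $2\le N\le\e^{-1/2}$ and $r_2=\e^{1/8}/N$. Suppose that $\phi(t)=\mathbb P_N\phi(t)$ is constant or solves $\phi_t=\cA\phi$. There is $\phi\inn(t)$, supported in $\{|w|\le r_2\}$, such that $|\phi\inn|\ls|\phi|$, $|\langle\bV,\phi\inn\rangle|\lx r_2^2|\phi|\sqrt D$, and
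\begin{multline*}
\Big|\frac d{dt}\langle\bV,\phi-\phi\inn\rangle-\langle\bV,\phi_t-\cA\phi\rangle-\mathcal N(\phi)\Big|\\
\ls\big(L^{-1/2}|\phi|+\e^{1/20}\|\phi\|_\cV\big)\sqrt D+\e^{1/10}N^{-1}|\phi|D.
\end{multline*}
\end{lemma}

\begin{proof}
Let $r_1=\e^{1/4}/N$. Choose a logarithmic cutoff $\chi(|w_{\theta(t)}|)$, equal to $1$ for $|w|\le r_1$ and to $0$ for $|w|\ge r_2$, with $|\nb^k\chi|\ls L^{-1}|w|^{-k}$ for $k=1,2$. Near $\xi$, write $\phi_1=\nb^\perp\varphi$ with $\varphi=0$ on $\Gamma$. Set
\[
\phi\inn=\big(\nb^\perp(\chi\varphi),\ \chi\,(\phi_2-\phi_2(\xi))\big).
\]
This is an admissible test function. Both $\varphi$ and $\phi_2-\phi_2(\xi)$ are $O(|w||\phi|)$. Hence $|\phi\inn|\ls|\phi|$, and by \eqref{Bern},
\begin{equation}\label{capac}
\|\phi\inn\|_\cV\ls L^{-1/2}|\phi|+(r_2N)^{1/2}\|\phi\|_\cV.
\end{equation}
By Sobolev's inequality, the $L^2$ norm of $|\bu|+|g|+|\nb g|$ on $\{|w|<r_2\}$ is $\lx\min(1,r_2\sqrt D)$. This gives the bound on $\langle\bV,\phi\inn\rangle$.

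Now use \eqref{weak} with $\phi-\phi\inn$. The terms $\langle\cA\bV,\phi\inn\rangle$ and $\mathcal N(\phi\inn)$ are controlled by \eqref{capac}. The sources are tested only on $\{|w|>r_1\}$, which carries mass $O(\e/r_1)=O(\e^{1/4})$. By \eqref{drift}, they contribute $O(|\phi|(\e^{1/8}\sqrt D+\e^{10}D))$.

It remains to treat $\pd_t\phi\inn=(\phi_t)\inn+\dot\theta\,\pd_\theta\phi\inn$. The first part contributes $\lx r_2^2N^2\|\phi\|_\cV\sqrt D$. Both components of $\pd_\theta\phi\inn$, and the gradient of the second, are $O(|\phi|/(r_1+|w|))$. So the second part contributes
\[
\lx\cS|\phi|\min(1,r_2\sqrt D)\lx r_2|\phi|D.\qedhere
\]
\end{proof}

\begin{proposition}\label{Ptime}
Under \eqref{H}, we have $\int_JD\lx|J|+\e$ for every interval $J\subset[t_0,t_1]$.
\end{proposition}

\begin{proof}
Extend $D$ by $1$ outside $[t_0,t_1]$. Let $\bar D(\tau)$ be its largest mean over an interval of length $\tau$. Fix a small $\ga>0$ and a large $B$. We claim that, for $\e+\delta$ small,
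\begin{equation}\label{iter}
\bar D(\tau)\le C_0\big(\bar D(B\tau)+L\big)\qquad\text{if }\e^{1-\ga}\le\tau\le\e^\ga,
\end{equation}
with $C_0$ independent of $B$ and $\ga$. Since $\bar D(\tau)\ls\e^{-\ga}$ for $\tau\ge\e^\ga$, iteration gives
\[
\bar D(\e^{1-\ga})\ls\e^{-\ga-\log(C_0+1)/\log B}.
\]
This proves the proposition, as $\ga$ and $B$ are arbitrary.

To prove \eqref{iter}, write $\bar D=\bar D(B\tau)$ and $N^2=B/\tau$. Note that $\tau\bar D\le\tau+\delta=o(1)$. Consider an interval $[s,s+\tau]$ that meets $[t_0,t_1]$. Choose $t'\in[s-\tau,s]$ with $D(t')\ls B\bar D$, and then $t''\in[t'-B\tau,t']$ with $D(t'')\ls\bar D$. If either range extends to the left of $t_0$, choose $t_0$ instead. Put $\phi_*=\mathbb P_N\bV(t')$ and $X=\|\phi_*\|_\cV$. Then
\begin{equation}\label{high}
\|\bV(t')-\phi_*\|^2\ls N^{-2}D(t')\ls\tau\bar D.
\end{equation}

\emph{Step 1: low frequencies.} Apply Lemma \ref{Ltest} on $[t'',t']$ to $\phi(t)=e^{-(t'-t)\cA}(1+\cA)\phi_*$. Here $|\phi|+\|\phi\|_\cV\ls N^2X$ and $\|\phi_1\|_4\ls N^{3/2}X$. Also $\langle\bV,\phi\rangle$ equals $X^2$ at $t'$, and is $O(X\bar D^{1/2})$ at $t''$. Using the second bound in \eqref{NS} and $\int_{t''}^{t'}D\le B\tau\bar D$, we find
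\[
X^2\le CX\bar D^{1/2}+C_B\big(L^{-1/2}+(\tau\bar D)^{1/4}\big)X\bar D^{1/2}.
\]
Hence $X^2\ls\bar D$, with a constant independent of $B$.

\emph{Step 2: energy balance.} Let $t=\min(s+\tau,t_1)$ and $Z=\int_{t'}^tD$. By \eqref{FR} and \eqref{drift},
\[
\cF(n(t'))-\cF(n(t))\le\tau\bar D+C\int_{t'}^t\cS\le\tfrac14Z+C\tau(\bar D+L).
\]
By \eqref{high},
\[
\tfrac12\|\bV(t')\|^2-\tfrac12\|\bV(t)\|^2\le C\tau\bar D-\tfrac12\|\bV(t)-\phi_*\|^2-\langle\bV(t)-\bV(t'),\phi_*\rangle.
\]
We estimate the last term by Lemma \ref{Ltest} with $\phi=\phi_*$. Since $|\phi_*|\ls\sqrt LX$ and $X/N\ls1$, the time integrals are at most $CX\sqrt{\tau Z}+o(Z)$. The boundary term at $t'$ is $O(\tau\bar D)$. At $t$ we have
\[
|\langle\bV(t),\phi\inn\rangle|\le\tfrac12\|\bV(t)-\phi_*\|^2+Cr_2^2|\phi_*|^2,\qquad r_2^2|\phi_*|^2\le\tau\bar D.
\]
Since $Z\le2\tau+\cJ(t')-\cJ(t)$, we conclude that $Z\le\frac12Z+C\tau(\bar D+L)$. This is \eqref{iter}.
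\end{proof}

\begin{corollary}\label{Cgood}
Let $t\in[t_0,t_1]$.

\textup{(i)} Fix $\beta\in(0,1)$, and let $t^*\le t$ be the last time with $D(t^*)\le\e^{-\beta}$. Then $t-t^*\lx\e^{1+\beta}$ and $\int_{t^*}^t\cS\lx\e^{1+\beta/2}$.

\textup{(ii)} If $D(t)\le\e^{-1/2}$ and $t'\in[t_0,t]$, then $\|\bV(t)\|^2\ls\|\bV(t')\|+\sqrt{t-t'}+o(1)$.
\end{corollary}

\begin{proof}
For (i), let $J=[t^*,t]$. Then $\e^{-\beta}|J|\le\int_JD\lx|J|+\e$. This gives the bound on $|J|$ and $\int_JD\lx\e$. Now use \eqref{drift}.

For (ii), take $N=\e^{-1/2}$, so that $\|\bV(t)-\mathbb P_N\bV(t)\|=o(1)$. Apply Lemma \ref{Ltest} to $\phi(s)=e^{-(t-s)\cA}\mathbb P_N\bV(t)$. Here $\int\|\phi\|_\cV^2\ls1$, $|\phi|\ls N$ and $\|\phi\inn\|=o(1)$. By \eqref{NS} and \eqref{Bern}, the time integrals are at most $C(\int_{t'}^tD)^{1/2}+o(1)$.
\end{proof}

\section{Inner Problem: The Effect of Curvature}\label{S5}

We keep \eqref{H}, fix $\ga\in(0,\frac18]$, and put $E=\e^{1+\ga/2}D$.

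\subsection{Parameters of the spot}
Let $\chi$ be a standard cutoff, equal to $1$ on $[0,1]$. At every time define
\[
\zeta=p+i\la=i\e^2+\frac1{4\pi}\int n\,w\,\chi(|w|/\sqrt\e),\qquad U=U_\zeta,\qquad y=w-p.
\]
Then $\e^2\le\la\le|\zeta|\ls\e$ and $|\dot\zeta|\ls\cS$. If $D\le1/\e$, then \eqref{Ustar} gives $|\zeta-\zeta_*|\lx\e^{3/2}\sqrt D$. Also $\int|U_\zeta-U_{\zeta_*}|(|y|+\la)\ls|\zeta-\zeta_*|$. Indeed, this follows from the mean value theorem if $|\zeta-\zeta_*|\le\la/2$, and by estimating the two bubbles separately otherwise. Therefore
\begin{equation}\label{dU}
d_U:=\int|n-U|\min(|y|+\la,\e^\ga)\lx\e^{1+\ga}\sqrt D,\qquad d_U\ls\e.
\end{equation}
For $D>1/\e$, the first bound follows from the second.

Let $\alpha_0\asymp1$ be the value of $\alpha$ at $y=0$, and put $\kappa_0=8\pi\sqrt{\alpha_0}\,\kappa(\xi)$. Let $R(t)\in[\e^{3/4},\e^\ga]$ solve $(R^2)'=-4\alpha_0$. Write $s=|y|/R$ and $\bar s=\min(s,1)$. For $a=0$ or $a\in(1,2)$, define
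\[
\Psi_a(s)=\int_0^s\tau^{a+1}e^{-\tau^2}d\tau,\qquad\psi=R^2\Psi_a(s).
\]
We cut off $\nb\psi$ at $|y|\asymp r_0$. This causes errors $O(\e^{10}D)$, which we do not mention again. The two inner functionals are
\[
I=R^2\int n\Psi_0(s)\asymp R^2\int n\bar s^2,\qquad W=\int n\Psi_a(s)\quad(1<a<2).
\]

\begin{lemma}\label{Lvir}
There is $\Lambda(t)$, with $|\Lambda|\le C\la^2+\e E$ and $|\Lambda|\lx\e^2$, such that
\begin{align}
(I+\Lambda)'&=-\kappa_0\la+O\big(E+R^{-2}(\la^2+\e E)\big),\label{V1}\\
R^2W'&=-\alpha_0(2-a)\int ns^ae^{-s^2}+O\Big(E+\int n\bar s\int n\bar s^{a-1}\Big).\label{V2}
\end{align}
Moreover,
\begin{align}
I+L\la^2&\le C(I+\Lambda)+C'\e E,\label{coer}\\
I+|\Lambda|&\lx\la_*^2+R^2\|n-U_*\|_1+\e E\qquad\text{if }D\le1/\e.\label{Iup}
\end{align}
\end{lemma}

\begin{proof}
Put $\tilde g=c-v_0$. On the support of $\nb\psi$ we have $|\nb\tilde g|\le C+|\nb g|$ and $\Delta_x\tilde g=c+\iota c_t$, and $\pd_\nu\tilde g=0$ on $\Gamma$. With derivatives in $y$ on the right,
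\begin{equation}\label{split}
-\int j\cdot\nb_x\psi\,dx=\int n\,\alpha(\Delta\psi+\nb v_0\cdot\nb\psi)+\int n\,\alpha\nb\tilde g\cdot\nb\psi.
\end{equation}

\emph{Step 1: the flat part.} Split $\alpha=\alpha_0+(\alpha-\alpha_0)$ in the first integral. Symmetrization gives $\int n\,y\cdot\nb v_0=-8\pi$. Apply Lemma \ref{Lint} to $\nb\psi-\psi''(0)y$. The part with $\alpha_0$ becomes
\[
\alpha_0\int nh+O\Big(\int n\bar s\int n\bar s^{a'-1}\Big),\qquad h=\psi''-\frac{3\psi'}{|y|}+2\psi''(0).
\]
Here $a'=2$ if $a=0$, and $a'=a$ otherwise. Explicitly,
\[
h=2\big(1-(1+s^2)e^{-s^2}\big)\ge0\quad(a=0),\qquad h=(a-2-2s^2)s^ae^{-s^2}\quad(a>1).
\]

\emph{Step 2: curvature.} The field $X=(\alpha-\alpha_0)\nb\psi$ is tangent to the boundary, and $|\nb X|\ls\min(|y|,R)$. Hence $|k_X|\ls\min(|y_1|+|y_2|,R)$. Since $\la\|n-U\|_1\le d_U$, replacing $n$ by $U$ in the part with $\alpha-\alpha_0$ costs $O(d_U)$. For the bubble, this part equals
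\begin{align*}
\int(\alpha-\alpha_0)\nb\cdot(\tilde U\nb\psi)\,dy&=-\int\tilde U\,\nb\alpha\cdot\nb\psi\,dy\\
&=-\psi''(0)\kappa_0\la+O(\la^2/R+\e^2L).
\end{align*}
We used $\int yU=4\pi i\la$ and $\pd_2\alpha=2\kappa\sqrt\alpha$. All these errors are $O(E)$.

\emph{Step 3: the drifts.} We treat together the last term of \eqref{split} and the transport term $\int n(\pd_ty+\bu\cdot\nb_xy)\cdot\nb\psi$. By \eqref{drift} and \eqref{dU}, replacing $n$ by $U$ costs $O(E)$. If $a>1$, then $\int U|\nb\psi|\ls\la^2/R$, so both terms are $O(E)$.

Let $a=0$ and $b=\e^{-1/8}$. Choose $\Theta=\Theta_b(|y|/\la)$ with $\int\Theta\,dy=0$, where $\Theta_b(\tau)=4/(1+\tau^2)$ on $[0,b]$, $|\Theta_b'|\ls Lb^{-3}$ on $[b,2b]$, and $\Theta_b=0$ beyond $2b$. Then
\[
\|\tilde U\nb\psi+\nb\Theta\|_1\lx\la/b+\la^2/R\ls\e^{9/8},\qquad\|\Theta\|_2\ls\la.
\]
So we may replace $\tilde U\nb\psi$ by $-\nb\Theta$. On the support of $\Theta$ we may also interchange $\alpha$ and $\alpha_0$. Each change costs $O(E)$.

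The fluid term becomes a multiple of $\int\bu\cdot\nb_x\Theta\,dx=0$. Next, $\pd_ty$ is a real constant plus $O(\cS|w|^2)$, and the constant contributes nothing. Thus the transport term is $O(E)$. Finally,
\[
-\alpha_0\int\nb\Theta\cdot\nb\tilde g\,dy=\alpha_0\int\Theta(c+\iota c_t)\,dx=\iota\int\Theta c_t\,dy+O(E).
\]
We have shown that
\begin{equation}\label{static}
\begin{split}
-\int j\cdot\nb_x\psi\,dx={}&\alpha_0\int nh+\psi''(0)\Big(\iota\int\Theta c_t\,dy-\kappa_0\la\Big)\\
&+O\Big(E+\int n\bar s\int n\bar s^{a'-1}\Big).
\end{split}
\end{equation}

\emph{Step 4: the term with $c_t$.} Since $\Theta$ is radial with mean zero, $\Theta=-\Delta_y\Pi$ for a radial function $\Pi=\la^2\Pi_b(|y|/\la)$ supported in $\{|y|\le2b\la\}$. Consider the measure $\mathsf m=-\Delta c-U=(n-U)-v-\Delta g$. With $\Pi_t$ taken at fixed $x$,
\[
\int\Theta c_t\,dy=\frac d{dt}\int\Pi\,\mathsf m-\int\Pi_t\,\mathsf m+\dot\la\int\Pi\,\pd_\la\tilde U\,dy-\int\tilde U\,\pd_ty\cdot\nb\Pi\,dy.
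\]
The last term is $O(E)$, as in Step 3. The third equals $-c_b\la\dot\la$, where $c_b=4\int\Theta\,(\la^2+|y|^2)^{-1}dy$ is bounded and independent of time.

Each of $f=\Pi/\la$ and $f=\Pi_t/\cS$ satisfies $|f|\lx\la$ and $|\nb f|\lx\la/(\la+|y|)$. Integrating $\Delta g$ by parts, we get
\[
\Big|\int f\,\mathsf m\Big|\lx d_U+\la(b\la)^2+\la\min(1,b\la\sqrt D)\lx\min(\e,\e^{1+\ga}\sqrt D).
\]
Hence $\Lambda=\iota(\frac12c_b\la^2-\int\Pi\,\mathsf m)$ has the stated bounds, and $\iota\int\Theta c_t\,dy=-\Lambda'+O(E)$.

\emph{Step 5: conclusion.} The motion of $R$ contributes $-\alpha_0\int nh$ to $I'$, and $2\alpha_0\int ns^{a+2}e^{-s^2}$ to $R^2W'$. Also
\begin{equation}\label{first}
R\int n\bar s\ls\la+d_U\ls\min(\e,\la+E).
\end{equation}
Now \eqref{V1} and \eqref{V2} follow from \eqref{static}. With $r_*=\e^{1-\ga/4}\le R$ we have
\[
I\gtrsim\int n\min(|y|,r_*)^2\ge L\la^2/C-r_*d_U.
\]
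Together with the bound on $\Lambda$, this gives \eqref{coer}. Comparing $n$ with $U_*$ gives \eqref{Iup}, because $|\zeta-\zeta_*|^2\le\e E$.
\end{proof}

\subsection{The width follows the outer mass}
Positive curvature prevents the spot from being much wider than the outer mass.

\begin{proposition}\label{Pup}
Assume \eqref{H}. Suppose that $\kappa(\xi)\ge1/A$ and $\int nr^5\le\e^{1+16\ga}$ on $[t_0,t_1]$. Suppose also that $t_1-t_0\ge1$ or $\ell(t_0)\le\e^{1+\ga}$. Then $\ell(t_1)\le\e^{1+\ga/20}$, provided $\e+\delta$ is small.
\end{proposition}

\begin{proof}
Let $t^*\le t_1$ be the last time with $D\le\e^{-\ga/6}$. Take $a=2-\ga/6$ and $R(t^*)^2=\e^{a-1}$. Follow $R$ backward until the time $t'$ at which $R=\e^\ga$ or $t'=t_0$. For a small fixed $\eta>0$, put
\[
\Xi=W+\eta R^{-2}(I+\Lambda),\qquad Z=\int ns^ae^{-s^2}.
\]
We have $\int n\bar s^2\le\int n\bar s^a\ls Z+W$. By Young's inequality, \eqref{V1} and \eqref{V2} give
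\[
R^2\Xi'\le-\alpha_0(2-a)Z+C\eta(Z+W)-\eta\kappa_0\la+C_\eta\Big(\int n\bar s\Big)^a+\frac{C\la^2}{R^2}+CE.
\]
Since $R^2\ge\e^{a-1}$ and $a<2$, \eqref{first} shows that $(\int n\bar s)^a+\la^2/R^2=o(\la+E)$. The curvature term absorbs the part $o(\la)$. By \eqref{coer}, $W\le\Xi+CE$. Thus
\[
R^2\Xi'\le C\eta\,\Xi+CE.
\]

We claim that $|\Xi(t')|\lx\e^{1+\ga/2}$. If $R(t')=\e^\ga$, split at $r=\e^{3\ga}$ to get $\int n\bar s^2\ls\e^{1+\ga}+\e^{-15\ga}\int nr^5$, and use $|\Lambda|\lx\e^2$. Otherwise $t'=t_0$ and $t_1-t_0<1$, so $\ell(t_0)\le\e^{1+\ga}$. The claim then follows from \eqref{Iup} and \eqref{Ustar}.

Proposition \ref{Ptime}, applied on dyadic ranges of $R^2\ge\e$, gives $\int DR^{-2}dt\lx1$. By Gronwall's inequality, $\Xi(t^*)\lx\e^{1+\ga/2-C\eta}$. For small $\eta$, \eqref{coer} now gives $\int n\bar s^2\ls\e^{1+\ga/3}$ at $t^*$. Consequently
\[
\ell(t^*)\ls R\Big(\int n\bar s^2\Big)^{1/2}+\int n\bar s^2\ls\e^{1+\ga/12}.
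\]
By Corollary \ref{Cgood}(i), $|\ell(t_1)-\ell(t^*)|\lx\e^{1+\ga/12}$.
\end{proof}

Conversely, the spot is never much narrower than the outer mass.

\begin{proposition}\label{Plow}
Assume \eqref{H} with $t_1-t_0\ge1$, and fix $\si\in(0,\frac1{200}]$. If $\int nr^2\ge\e^{1+\si}$ on $[t_0,t_1]$ and $\e+\delta$ is small, then $\|n(t_1)\|_2\ls\e^{-1-3\si}$.
\end{proposition}

\begin{proof}
Take $\ga=\frac18$, and call a time good if $D\le\e^{-1/32}$. Let $t^*\ge t_1-\frac12$ be good, and set $R(t^*)^2=\e^{33/32}$. By Corollary \ref{Cgood}(i), there is a good $t'<t^*$ with $R(t')^2\asymp\e^{1+2\si}$. There $I\gtrsim R^2\int n\min(|y|,1)^2\gtrsim\e^{2+3\si}$. By \eqref{coer}, the same bound holds for $I+\Lambda$.

Since $\la\le R^2+\la^2/R^2$, \eqref{V1} and \eqref{coer} give
\[
(I+\Lambda)'\ge-\frac C{LR^2}(I+\Lambda)-CR^2-\frac{C\e E}{R^2}\qquad\text{on }[t',t^*].
\]
On this interval,
\[
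\int\frac{dt}{LR^2}\ls1,\qquad\int R^2dt\ls\e^{2+4\si},\qquad\int\frac{\e E}{R^2}dt\lx\e^{2+1/32},
\]
the last by Proposition \ref{Ptime}. Hence $(I+\Lambda)(t^*)\gtrsim\e^{2+3\si}$. On the other hand, \eqref{Iup} gives $(I+\Lambda)(t^*)\lx\la_*^2+\e^{2+1/64}$. As $3\si<\frac1{64}$, we get $\la_*\ge\e^{1+2\si}$, and so $\|n(t^*)\|_2\ls\e^{-1-2\si}$.

Let $\rho=\e^{1+3\si}$. For $t\ge t_1-\frac14$, let $t^*$ be the last good time before $t$. By Corollary \ref{Cgood}(i), the mass of $n(t)$ in any ball of radius $\rho$ is at most
\[
C\rho\|n(t^*)\|_2+C\rho^{-1}\int_{t^*}^t\cS=o(1).
\]
Lemma \ref{Lreg} gives $\int_{t_1-\rho^2}^{t_1}\|n\|_2^2\ls1$. By Lemma \ref{Lode} and the uniform Gronwall lemma, $\|n(t_1)\|_2\ls1/\rho$.
\end{proof}

\section{Linear Theory: Outer Problem}\label{S6}

Let $V=4\pi G_{\xi_\theta}$ and $\mathcal L_\theta=\Delta+\nb V\cdot\nb$. In this section and the next, $C_1$ depends only on $\Om$.

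\begin{lemma}\label{Lw}
For small $\si>0$ there are weights $\psi_\pm(x,\theta)\asymp r^{4\mp\si}$, where $r=|x-\xi_\theta|$, that satisfy the Neumann condition and
\begin{gather*}
r|\nb\psi_\pm|+r|\pd_\theta\psi_\pm|+r^2|\nb^2\psi_\pm|\ls\psi_\pm,\\
\pm\big(\mathcal L_\theta+\mu(\xi_\theta)\big)\psi_\pm\le C_1\si\psi_\pm-r^{2\mp\si}/C_\si.
\end{gather*}
\end{lemma}

\begin{proof}
First fix $\theta$, and let $\varphi>0$ be the minimizer that defines $\mu$. Since $\Delta V=V$ away from $\xi_\theta$, the function $\psi_0=e^{-V/2}\varphi$ solves $\mathcal L_\theta\psi_0=-\mu\psi_0$. In the variable $w$, the equation for $\varphi$ is
\[
-\Delta\varphi+\big(4|w|^{-2}+O(|w|^{-1})\big)\varphi=0.
\]
Comparison with $|w|^2\pm|w|^{5/2}$ gives $\varphi\asymp r^2$. Thus $\psi_0\asymp e^{-V}\asymp r^4$, and rescaled Schauder estimates bound the derivatives. For $q=1\mp\si/4$,
\begin{align*}
\mathcal L_\theta\psi_0^q&=-q\mu\psi_0^q+q(q-1)\psi_0^{q-2}|\nb\psi_0|^2,\\
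\mathcal L_\theta e^{-qV}&=\big(q(q-1)|\nb V|^2-qV\big)e^{-qV}.
\end{align*}
Since $|\nb V|\sim4/r$, the function $\psi_0^q+\si'e^{-qV}$ satisfies the required inequality if $\si'>0$ is small enough.

Transport this function to nearby values of $\theta$ by the flow of $T$. The Neumann condition is preserved. The transported operator changes by $o(1)(|\nb^2\cdot|+r^{-1}|\nb\cdot|)$, and $\mu$ is continuous by its variational definition. The term $r^{2\mp\si}/C_\si$ absorbs these changes. The inequality is linear in the weight, so a partition of unity in $\theta$ finishes the construction.
\end{proof}

By Korn's inequality, $\bu=\omega(t)x^\perp+\bu'$ with $\|\bu'\|_{H^1}^2\ls\cD$. Here $\omega=0$ unless $\Om$ is rotationally symmetric, in which case we centre it at the origin. In that case we choose $z$ and the weights equivariantly. The rigid rotation then does not change $\int n\psi_\pm(x,\theta(t))$.

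\begin{lemma}\label{Lout}
Fix $A,B\ge1$. Suppose that $\ell$ is small and $Q\le AL$ for some $L\ge1$. Then, with $C_\si$ depending also on $A$ and $B$,
\[
\pm\Big(\frac d{dt}+\mu(\xi)\Big)\int n\psi_\pm\le(C_1\si+C_\si L\cD)\int n\psi_\pm+C_\si\ell^{2-\si}+e^{-2BL}D.
\]
\end{lemma}

\begin{proof}
Let $a=2\mp\si$. The derivative is $\int n\mathcal L_\theta\psi_\pm$ plus an interaction error and drift terms. By Lemma \ref{Lint}, the interaction error is $O(\ell\int nr^{a-1})$. The drift terms come from $\bu'$, from $\nb g$, and from the part of $\dot\theta$ due to $j$ and $\bu'$. By \eqref{dual} with $\log N\asymp L$ and Lemma \ref{Lstat}, they are at most $C_\si\sqrt{L\cD}\int nr^{a+1}+e^{-2BL}D$. Apply Young's inequality to both, and use the term $\int nr^a/C_\si$ from Lemma \ref{Lw}.
\end{proof}

\section{Inner--outer System: Proof of Theorem \ref{T2}}\label{S7}

\subsection{Trapping}
Let $\Sigma\subset\Gamma$ be a connected component of a level set of $H$, with $\kappa>0$ on $\Sigma$. Let $\Sigma'$ be a closed connected neighbourhood of $\Sigma$ in $\Gamma$ on which $\kappa>0$, and at whose endpoints, if any, $H\ne H|_\Sigma$. There are arbitrarily small such neighbourhoods.

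Put $\mu_0=\min\mu$. Fix $B$ larger than $1+\max\mu$ plus the constant in $Q'\ls D$. Given a time $t_*$, let $\ell_*=\ell(t_*)$ and
\[
Y_\pm(t)=\int n\psi_\pm+\ell_*e^{-B(t-t_*)},\qquad L_t=\log(1/\ell_*)+t-t_*.
\]

\begin{proposition}\label{Ptrap}
For $A\ge1$ and small $\si>0$ there is $\delta>0$ with the following property. Suppose that at time $t_*$,
\[
\ell_*+\operatorname{dist}(\xi,\Sigma)+\|\bu'\|_2+\|g\|_{H^1}\le\delta,\qquad\cD\le A,\qquad Q\le A\log(1/\ell_*).
\]
Suppose also that $\int_{t_*}^t\cD\le\delta$ whenever $\ell\le\sqrt{\ell_*}$ and $\xi\in\Sigma'$ throughout $[t_*,t]$. Then for all $t\ge t_*$,
\begin{gather}
Y_+\le\ell_*^{2/3}e^{-\mu_0(t-t_*)/2},\qquad\ell\le Y_-^{1-\si},\qquad\xi\in\Sigma',\label{boot}\\
(\log Y_+)'\le-\mu(\xi)+(C_1+1)\si+C_\si L_t\cD.\label{Yp}
\end{gather}
\end{proposition}

\begin{proof}
The three conditions \eqref{boot} hold strictly at $t_*$. We assume them on $[t_*,t]$ and show that they hold strictly at $t$. Since $e^{-BL_t}\le Y_-\ls Y_+$, we have $\ell\le\sqrt{\ell_*}$, and so $\int_{t_*}^t\cD\le\delta$. Also $\log(1/Y_\pm)\asymp L_t$, and $Q\ls L_t$ by Lemma \ref{Lode}.

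\emph{The outer mass.} We have $\ell^{2-\si}\le Y_-^{3/2}$, so the last two terms in Lemma \ref{Lout} are absorbed. We obtain \eqref{Yp} and
\begin{equation}\label{Ym}
(\log Y_-)'\ge-B-1-C_\si L_t\cD.
\end{equation}
Since $\int_{t_*}^tL_s\cD\,ds\le\delta L_t$ and $Y_+(t_*)\ls\ell_*$, integrating \eqref{Yp} improves the first condition.

\emph{The width.} If $t\ge t_*+2$, choose $t_0\in[t-2,t-1]$ with $\cD(t_0)\le1$. Otherwise let $t_0=t_*$. Then \eqref{H} holds on $[t_0,t]$, with $\e=\sup_{[t_0,t]}Y_-^{1-\si}$ and a larger fixed $A$. On this interval $\int nr^5\ls Y_-\le\e^{1+\si}$. If $t_0=t_*$, then also $\ell_*\le\e^{1+\si}$.

Proposition \ref{Pup} with $\ga=\si/20$ gives $\ell(t)\le\e^{1+\si/400}$. By \eqref{Ym}, $\e\le Y_-(t)^{1-\si-o(1)}$ as $\delta\to0$. This improves the second condition.

\emph{The position.} If $\Om$ is rotationally symmetric, then $\Sigma'=\Gamma$ and there is nothing to prove. Otherwise $\bu=\bu'$ and $\|\bV\|^2\ls\cD$. Let $t^*\le t$ be the last time with $D\le\e^{-1/2}$. Within distance $\sqrt\delta$ before $t^*$ we find either $t_*$ or a time with $\cD\le\sqrt\delta$. Corollary \ref{Cgood} gives $\|\bV(t^*)\|=o(1)$ and $|\xi(t)-\xi(t^*)|=o(1)$. By \eqref{FR},
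\[
\cR(\xi(t))=\cJ(t^*)+o(1)=\cJ(t_*)+o(1)=\cR|_\Sigma+o(1).
\]
Hence $\xi(t)$ is not an endpoint of $\Sigma'$.
\end{proof}

\subsection{Entering the trapped regime}
The next lemma needs no assumption on the curvature.

\begin{lemma}\label{Lstart}
Suppose that $\|n\|_\infty$ is unbounded. Then there are a component $\Gamma$ and times $t_k\to\infty$ at which
\[
\ell\to0,\qquad\cD\to0,\qquad Q\ls\log(1/\ell),\qquad\xi\to\xi_*\in\Gamma.
\]
The point $\xi_*$ is critical for $H$, and $\kappa(\xi_*)\ge0$.
\end{lemma}

\begin{proof}
\emph{The times.} By the proof of Theorem \ref{T1}, $Q$ is unbounded on $[1,\infty)$. Put
\[
X=\|\nb\log n\|_2^2,\qquad q=\int\log\frac{4\pi}{|\Om|n}.
\]
Jensen's inequality gives $0\le q\ls Q$. Adding \eqref{MT} for $f=\pm\log n$ gives $Q\ls1+X$. By \eqref{dual} and $\|v\|_{H^1}^2=\int nv$, we have $\|\nb c\|_2^2\ls\cP$. Thus
\[
q'=-X+\int\nb\log n\cdot\nb c\le-Q/C+C\cP.
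\]

For large integers $k$, let $s_k$ be the first time after $1$ with $Q=k$. Let $J_k=[s_k-T_0,s_k]$. On $J_k$ we have $k-C(1+T_0)\le Q\le k$, by Lemma \ref{Lode}. For a large fixed $T_0$, integrating $q'$ gives $\int_{J_k}\cP\ge k$.

By Lemma \ref{Lstat}, $\cP\le Ck+\log D$ on $J_k$. So $\cP\gtrsim k$ on a subset of $J_k$ whose measure is bounded below. Choose $t_k$ in this subset with $\cD(t_k)\ls\int_{J_k}\cD$. The intervals $J_k$ have bounded overlap, because $Q$ grows by at most $C(1+T_0)$ in time $T_0$. Hence $\sum_k\cD(t_k)<\infty$, and $k\cD(t_k)\to0$ along a subsequence.

At these times $\cP\asymp k$, and $\cI\to1$ by \eqref{ID}. Lemma \ref{Lbub} applies, and gives $\la_*\ls\ell\le\la_*^{1-o(1)}$, where $\la_*\asymp e^{-\cP}$. Passing to a further subsequence, we obtain the first assertions.

\emph{The point is critical.} Since $\cI\to1$,
\[
o(1)=\int(\nb n-n\nb v)\cdot T=-\int n\,\nb\cdot T-\frac12\iint k_T\,n\otimes n.
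\]
Near $\Gamma$, the flow of $T$ preserves $|z'|^2dx$ and $G-K$. So $k_T$ is bounded, and is continuous at $(\xi_*,\xi_*)$. The right-hand side therefore tends to the value at $\xi_*$ of
\[
\pd_\theta\big(4\pi\log|z'(\xi_\theta)|^2-8\pi^2K(\xi_\theta,\xi_\theta)\big)=-8\pi^2\pd_\theta H(\xi_\theta).
\]

\emph{The curvature is nonnegative.} Condition \eqref{H} holds on $\{t_k\}$ with $\e=\ell(t_k)$. For $\ga=\frac18$ we have $|\zeta-\zeta_*|+E=o(\la)$. Use \eqref{static} with $a=0$ and $R^2=B_1\la$, where $B_1$ is fixed. By \eqref{tail} and the Gaussian decay of $\nb\psi$, we have $\int n|\nb\psi|^2\le C_{B_1}\la^2L$. Hence the left-hand side of \eqref{static} is $O(\la\sqrt{L\cD})=o(\la)$.

On the right-hand side, $h\ge0$ and $|\iota\int\Theta c_t|\ls\la\sqrt\cD$. Also $(\int n\bar s)^2\ls\la/B_1$ by \eqref{first}. Thus $\kappa_0\ge-C/B_1-o(1)$, and $B_1$ is arbitrary.
\end{proof}

\subsection{Proof of part (a)}
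Take $t_k$ and $\xi_*$ from Lemma \ref{Lstart}. Let $\Sigma$ be the component of $\{H=H(\xi_*)\}$ containing $\xi_*$. It consists of critical points, so $\kappa\ne0$ on it. As $\Sigma$ is connected and $\kappa(\xi_*)\ge0$, we have $\kappa>0$ on $\Sigma$.

For every small $\si$ and every $\Sigma'$, Proposition \ref{Ptrap} applies with $t_*=t_k$ for large $k$. In particular $\xi(t)$ is defined for large $t$, and $\operatorname{dist}(\xi(t),\Sigma)\to0$. Extend $\xi$ continuously to earlier times, and put $\mathcal M(t)=\int_0^t\mu(\xi(s))\,ds$.

Since $\cD\in L^1(0,\infty)$, we have $\int_{t_*}^tL_s\cD\,ds=o(t)$. Thus \eqref{Yp} and \eqref{boot} give
\[
\log\ell\le-\mathcal M(t)+C\si t+o(t),
\]
with $C$ independent of $\si$.

By the Cauchy--Schwarz inequality, $\int n\psi_-\gtrsim e^{-Q}$. By the choice of $B$, it follows that $Y_-\le2\int n\psi_-$ for large $t$. The last two terms in Lemma \ref{Lout} are then $o(D\int n\psi_-)$. That lemma yields
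\[
\log\int n\psi_-\ge-\mathcal M(t)-C\si t-o(t).
\]
We have $\int n\psi_-\ls\int nr^2\ls\ell$, and $\si$ is arbitrary. Hence both $\ell$ and $\int nr^2$ equal $e^{-\mathcal M(t)+o(t)}$. This proves \eqref{rate2}. It also gives the lower bound in \eqref{rate1}, because $\|n\|_\infty\gtrsim\ell^{-2}$.

For the upper bound, let $t$ be large and $\e=e^{-(1-\si/3)\mathcal M(t)}$. Choose $t_0\in[t-2,t-1]$ with $\cD(t_0)\le1$. As $Q\ls t$, the hypotheses of Proposition \ref{Plow} hold on $[t_0,t]$. Therefore $\|n(t)\|_2\le e^{\mathcal M(t)+o(t)}$, and \eqref{Linf} completes the proof of \eqref{rate1}.

If $H$ is constant on no arc, then $\Sigma=\{\xi_*\}$. In a disc, $\mu$ is constant. This gives the last assertion. \qed

\subsection{Proof of part (b)}
Let $\xi_*=\xi_\theta$ be a maximum point of $H$ on $\Gamma$ in the first case, and the given local maximum in the second. Let $\Sigma$ be the component of its level set that contains it. We may choose $\Sigma'$ so that $H\le H(\xi_*)$ on $\Sigma'$.

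Let $n_0$ be the restriction of $U_{i\la}$ to $\Om$, multiplied by the factor $1+O(\la^2)$ that makes its mass $4\pi$. Take $c_0=(1-\Delta)^{-1}n_0$ and $\bu_0=0$. As $\la\to0$, we have $\ell(0)\asymp\la$ and $Q(0)\ls\log(1/\la)$. By Lemma \ref{Len}, $\cJ(0)\le\cR(\xi_*)+o(1)$, so all constants are uniform in $\la$.

The function $f=\log n_0-c_0$ satisfies $\Delta f=O(1)-c_0$. Its normal derivative is $-2\kappa$ on $\Gamma$, and is bounded on the rest of $\pd\Om$. Hence $\nb f$ is bounded, and $\cD(0)\ls1$. The data are smooth and positive, so $(n,c,\bu)$ is continuous at $t=0$ in $(H^1\cap C^0)\times H^2\times H^1$. The same bounds therefore hold at a small time $t_*>0$.

As long as $\ell\le\sqrt{\ell_*}$ and $\xi\in\Sigma'$, Lemma \ref{Len} gives
\[
\int_{t_*}^t\cD\le\cJ(0)-\cF(n(t))\le\cR(\xi_*)-\cR(\xi(t))+o(1)\le o(1).
\]
For small $\la$, Proposition \ref{Ptrap} applies. Thus $\ell(t)\to0$, and $\|n(t)\|_\infty\to\infty$. \qed

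\end{document}
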